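\documentclass[11pt]{article}
\usepackage[margin=1in]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\newtheorem{theorem}{Theorem}
\newtheorem{lemma}{Lemma}
\newtheorem{corollary}{Corollary}
\newcommand{\bR}{\mathbf{R}}
\newcommand{\bE}{\mathbf{E}}
\newcommand{\cV}{\mathcal{V}}
\newcommand{\cT}{\mathcal{T}}
\newcommand{\tO}{\widetilde O}
\newcommand{\eVI}{\epsilon_{\rm VI}}
\newcommand{\TV}{{\rm TV}}
\newcommand{\la}{\langle}
\newcommand{\ra}{\rangle}

\begin{document}
\title{Lazy Sampling Techniques for Large Matrix Games\\ and Variational Inequalities with Affine Monotone Operators}
\author{Claude}
\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
A first order method for a large bilinear saddle point problem spends its time on \emph{passes} through the data, that is, on calls to the oracle representing the domain and on multiplications by the payoff matrix. To reach accuracy $\epsilon$, methods based on linear minimization make about $\epsilon^{-2}$ passes, and proximal methods about $\epsilon^{-1}$. We show that most passes can be replaced with cheap random draws. First, an affine monotone variational inequality on a polytope with $N$ vertices is solved in $O(\epsilon^{-2/3}\ln N\ln(2/\epsilon))$ passes, provided a pass allows us to sample from a Gibbs distribution on the vertices. This covers all games generated by Dynamic Programming, and the exponent $2/3$ is optimal for oracles of finite precision. Second, a matrix game of size $Z$ (nonzero entries plus strategies) is solved in time $\tO(Z/\sqrt\epsilon+\epsilon^{-O(1)})$, and also in time $\tO(Z/\epsilon^{2/3}+Z^{3/4}/\epsilon)$. These bounds improve on the running time $\tO(Z/\epsilon)$ of smoothing and Mirror Prox with no assumption on the sparsity pattern.
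\end{abstract}

\section{Introduction}
Our starting point is the work of Cox, Juditsky and Nemirovski \cite{CJN} on bilinear Saddle Point (SP) problems and affine monotone Variational Inequalities (VI's) over domains given by a Linear Minimization Oracle (LMO). Their model example is a matrix game whose pure strategies are the trajectories of a finite control system, so that one LMO call is one pass of Dynamic Programming. They reach accuracy $\epsilon$ in a number of passes of order $\epsilon^{-2}$, or of order $K^2\ln(1/\epsilon)$ when the payoff matrix has rank $K$. The question behind this work is how many times one has to go through the data of a huge problem, if all the remaining work is to be cheap. The same question arises for a game given by the list of its $Z$ nonzero payoffs. The known answers are as follows.
\begin{itemize}
\item With an LMO alone, the order $\epsilon^{-2}$ cannot be improved in high dimension \cite{KY,Lan}.
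\item Proximal methods \cite{Nem,Nes} make $\tO(1/\epsilon)$ passes, and so solve a matrix game in time $\tO(Z/\epsilon)$. Randomization helps when the matrix is dense, far from square, or sparse in every row and column \cite{GK,CJST19,CJST20,CJJS24}. To our knowledge, no first order method was known to beat $Z/\epsilon$ for a square sparse matrix with some dense rows and columns.
\item If only matrix-vector products are counted, $\tO(\epsilon^{-2/3})$ of them suffice for a matrix game \cite{KOS}, and this count is optimal \cite{KS,WF}. As far as we know, these methods do not give a running time below $Z/\epsilon$ for general sparse matrices, since they also build and apply low-rank models of the matrix.
\end{itemize}
We prove three results.
\begin{enumerate}
\item[A.] Suppose the oracle minimizes ``softly,'' that is, gives access to a Gibbs distribution on the vertices of the domain. For Dynamic Programming this costs no more than an LMO call. Then every affine monotone VI can be solved with $\tO(\epsilon^{-2/3})$ passes and $\tO(\epsilon^{-4/3})$ draws (Theorem~\ref{th:soft}). In particular, matrix games can be solved in time $\tO(Z/\epsilon^{2/3}+Z^{3/4}/\epsilon)$.
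\item[B.] With such an oracle of finite precision, the exponent $2/3$ is the best possible (Theorem~\ref{th:low}).
\item[C.] For an explicitly given matrix one can go below this limit. Every matrix game can be solved in time $\tO(Z/\sqrt\epsilon+\epsilon^{-O(1)})$ (Theorem~\ref{th:sqrt}).
\end{enumerate}
Here is the idea, stated informally.
\begin{quote}
A Gibbs distribution computed in one pass can be reused, through rejection sampling, as long as its parameter stays near the place where it was computed. In a long proximal step the parameter travels far, but it travels along a straight line, up to corrections whose total size is controlled by how much the \emph{distribution} moves. A whole line segment is served by samplers at its two ends. So a new pass is needed only when the corrections add up, and this gives the exponent $2/3$.

For an explicit matrix we do not recompute all the weights, only those which have changed. We decompose the matrix into a part with few columns and a part with short columns. Changes caused by the first part are located by sketching, and changes caused by the second by scanning a few columns. Along a suitable regularization path both tasks cost $\tO(Z/\sqrt\epsilon)$.
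\end{quote}
Section \ref{s:soft} treats A and B, section \ref{s:sparse} treats C, and section \ref{s:rel} compares the results with earlier ones and records the origin of the tools. Several proofs are postponed to the Appendix. Time is counted in operations on real numbers, including $\exp$, $\ln$ and random draws. The symbol $\tO$ hides powers of the logarithms of $1/\epsilon$ and of the problem size, and $c,C$ denote positive absolute constants.

\section{Variational Inequalities on Domains Given by Soft Linear Minimization}\label{s:soft}
\subsection{Situation}\label{s:sit}
Let $\cV$ be a family of $N\ge3$ vectors in $\bR^K$, with repetitions allowed. Let $H={\rm Conv}(\cV)$ and $\Omega=\ln N$. We are given an affine monotone operator $F(z)=Qz+f$, normalized by
\begin{equation}\label{norm}
\|Q(a-b)\|\le1\quad\forall a,b\in\cV,\qquad\text{where}\quad\|\xi\|:=\max_{a,b\in\cV}\la\xi,a-b\ra .
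\end{equation}
The inaccuracy of $z\in H$ is $\eVI(z)=\max_{u\in H}\la F(u),z-u\ra\ge0$. When $F$ comes from a bilinear SP problem, this is the duality gap. For $\xi\in\bR^K$ put
\[
\Phi(\xi)=\ln\sum_{a\in\cV}e^{-\la\xi,a\ra},\qquad p_a(\xi)=e^{-\la\xi,a\ra-\Phi(\xi)},\qquad z(\xi)=\sum_{a\in\cV}p_a(\xi)a .
\]
On input $\xi$, a \emph{soft LMO} returns $\Phi(\xi)$, $z(\xi)$, and a sampler producing independent draws from $p(\xi)$. We distinguish two kinds of work.
\begin{itemize}
\item A \emph{pass} is an oracle call, a multiplication by $Q$, and $O(K)$ further operations.
\item A \emph{local operation} is one of the following: drawing $a$ from an existing sampler; adding a multiple of $a$ to a stored vector $y$; computing $\la Qy,a\ra$; computing $\la\xi,a\ra$ for a stored $\xi$.
\end{itemize}

\subsection{Preliminaries}
For distributions $p,q$ on $\cV$, let $z_p$ be the mean of $p$, let $V(p,q)=\sum p_a\ln(p_a/q_a)$ and $h(p,q)=\|\sqrt p-\sqrt q\|_2$, and let $\TV$ be the total variation distance. We use the following standard facts:
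\begin{gather}
\|F(z_p)-F(z_q)\|\le\TV(p,q)\le h(p,q)\le\sqrt{V(p,q)},\label{f1}\\
|\ln p_a(\xi+\zeta)-\ln p_a(\xi)|\le\|\zeta\|,\qquad\TV(p(\xi+\zeta),p(\xi))\le\|\zeta\|,\label{f2}\\
\Phi(\xi+\zeta)\le\Phi(\xi)-\la\zeta,z(\xi)\ra+\|\zeta\|^2/8,\label{f3}\\
\la\xi'-\xi,z(\xi')-z_q\ra=V(q,p(\xi))-V(q,p(\xi'))-V(p(\xi'),p(\xi)).\label{f4}
\end{gather}
The first inequality in (\ref{f1}) follows from (\ref{norm}), and (\ref{f3}) is Hoeffding's lemma. The next lemma estimates a difference of two means from draws alone, with no use of normalizing constants.

\begin{lemma}\label{l:est}
Let $a\sim p(\xi)$ and $b\sim p(\xi')$ be independent, and let $w=\tanh(\frac12\la\xi'-\xi,a-b\ra)$. Then
\[
\bE\,w(a-b)=z(\xi)-z(\xi'),\qquad\bE\,w^2\le2h^2(p(\xi),p(\xi')).
\]
\end{lemma}
\begin{proof}
Let $P_{ab}=p_a(\xi)p_b(\xi')$, so that $w=(P_{ab}-P_{ba})/(P_{ab}+P_{ba})$. Both $w(a-b)$ and $w^2$ are symmetric in $(a,b)$. Hence $\bE\,w(a-b)=\frac12\sum(P_{ab}-P_{ba})(a-b)=z(\xi)-z(\xi')$, and
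\[
\bE\,w^2=\frac12\sum\frac{(P_{ab}-P_{ba})^2}{P_{ab}+P_{ba}}\le\sum\big(\sqrt{P_{ab}}-\sqrt{P_{ba}}\big)^2=2\big[1-(1-h^2/2)^2\big]\le2h^2.\qedhere
\]
\end{proof}

\subsection{The algorithm}
Fix $\epsilon\in(0,1)$ and $\lambda\in[1,\epsilon^{-1/3}]$. Let $M$ be the power of $2$ in $[32\lambda^2,64\lambda^2)$, and let
\[
\gamma=2/M,\qquad T=\lceil8\Omega/(\lambda\epsilon)\rceil,\qquad J=\big\lceil\log_2\big(4\lambda^2\sqrt{T/\Omega}\big)\big\rceil .
\]
Note that $\lambda^2\Omega\le T$, and that $J$ and $\ln M$ are $O(\ln(2/\epsilon))$.

The \emph{proximal point} of $\theta\in\bR^K$ is the solution of $\xi^*=\theta+\lambda F(z(\xi^*))$. It exists by Brouwer's theorem, and it is unique by (\ref{f4}) and the monotonicity of $F$. We approximate it by epochs. An \emph{epoch} with center $\theta$ and starting point $\xi_0$ sets $\xi_\infty=\theta+\lambda F(z(\xi_0))$, performs for $s=0,\dots,M-1$ the steps
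\begin{equation}\label{step}
\begin{gathered}
a_s\sim p(\xi_s),\qquad b_s\sim p(\xi_0),\qquad w_s=\tanh\big(\tfrac12\la\xi_0-\xi_s,a_s-b_s\ra\big),\\
\xi_{s+1}=(1-\gamma)\xi_s+\gamma\xi_\infty+\gamma\lambda w_sQ(a_s-b_s),
\end{gathered}
\end{equation}
and returns $\xi_M$.

\paragraph{Outer loop.} Set $\theta_0=0$. Given $\theta_t$, run $J$ epochs with center $\theta_t$. The first starts at $\theta_t$, and each later one starts at the result of its predecessor. Let $\bar\xi_t$ be the last result, and set $\theta_{t+1}=\theta_t+\lambda F(z(\bar\xi_t))$. The output is $\hat z=\frac1T\sum_{t=1}^Tz(\theta_t)$.

\begin{lemma}\label{l:epoch}
In an epoch, let $\phi_s=V(p(\xi^*),p(\xi_s))$. Then, for all $s$,
\[
\bE\phi_s\le\phi_0,\qquad\bE w_s^2\le8\phi_0,\qquad\bE\phi_M\le\phi_0/4.
\]
\end{lemma}
\begin{proof}
Let $z^*=z(\xi^*)$. The function $\phi(\xi)=V(p(\xi^*),p(\xi))=\Phi(\xi)-\Phi(\xi^*)+\la\xi-\xi^*,z^*\ra$ is convex and vanishes at $\xi^*$. We have $\xi_{s+1}=(1-\gamma)[\xi_s+\frac{\gamma\lambda}{1-\gamma}g_s]+\gamma\xi^*$, where $g_s=F(z(\xi_0))-F(z^*)+w_sQ(a_s-b_s)$. By convexity and (\ref{f3}),
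\begin{equation}\label{rec}
\phi_{s+1}\le(1-\gamma)\phi_s+\gamma\lambda\la g_s,z^*-z(\xi_s)\ra+\frac{\gamma^2\lambda^2}{8(1-\gamma)}\|g_s\|^2 .
\end{equation}
Condition on the past. By Lemma \ref{l:est}, $g_s$ has mean $F(z(\xi_s))-F(z^*)$, so the middle term has nonpositive mean. By Lemma \ref{l:est}, (\ref{f1}) and the triangle inequality for $h$, the mean of $w_s^2$ is at most $4(\phi_s+\phi_0)$. Hence the mean of $\|g_s\|^2\le2\phi_0+2w_s^2$ is at most $10\phi_0+8\phi_s$. As $\gamma\lambda^2/(1-\gamma)\le1/15$, we get
\[
\bE\phi_{s+1}\le(1-\tfrac{14}{15}\gamma)\bE\phi_s+\tfrac\gamma{12}\phi_0 .
\]
Thus $\bE\phi_s\le\phi_0$, whence $\bE w_s^2\le8\phi_0$. Also $\bE\phi_M\le(e^{-28/15}+\frac{15}{168})\phi_0\le\phi_0/4$.
\end{proof}

\subsection{Lazy implementation of an epoch}
The vectors $\xi_s$ are stored implicitly, as
\[
\xi_s=\xi_\infty+(1-\gamma)^s(\xi_0-\xi_\infty+Qy_s),\qquad y_0=0,\quad y_{s+1}=y_s+\gamma\lambda(1-\gamma)^{-s-1}w_s(a_s-b_s).
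\]
So $\la\xi_s,a\ra$ costs $O(1)$ local operations, and $\xi_s$ itself costs a pass. It remains to draw $a_s$ without calling the oracle at $\xi_s$.

Define the \emph{load} of a set $I$ of steps as $\mu(I)=\gamma\lambda\sum_{s\in I}|w_s|$. By (\ref{norm}) and (\ref{step}), for $s\le s'$,
\begin{equation}\label{line}
\big\|\xi_{s'}-\xi_\infty-(1-\gamma)^{s'-s}(\xi_s-\xi_\infty)\big\|\le\mu([s,s')).
\end{equation}
Call $[s,s+r)$ \emph{dyadic} if $r$ is a power of $2$ dividing $s$. The epoch is executed by the call ${\rm Run}([0,M))$ to the following procedure.

\paragraph{Procedure ${\rm Run}(I)$, for dyadic $I=[s,s+r)$.}
\begin{enumerate}
\item Compute $\xi^0=\xi_s$ and $\xi^1=\xi_\infty+(1-\gamma)^r(\xi_s-\xi_\infty)$; if $r=1$, take $\xi^1=\xi^0$ instead. Write $\xi^\tau=(1-\tau)\xi^0+\tau\xi^1$ and $p^\tau=p(\xi^\tau)$. Call the oracle at $\xi^0,\xi^{1/2},\xi^1$, and compute
\[
B=\sum_a\sqrt{p^0_ap^1_a}=\exp\{\Phi(\xi^{1/2})-\tfrac12\Phi(\xi^0)-\tfrac12\Phi(\xi^1)\}.
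\]
\item If $B<1/4$, the call \emph{fails}: apply Run to the two halves of $I$ in turn.
\item Otherwise perform the steps $s'=s,s+1,\dots$ as long as $s'\in I$ and $\mu([s,s'))\le1$. If this stops at some $s'<s+r$, the call is \emph{interrupted}: split $[s',s+r)$ into at most $\log_2M$ dyadic intervals and apply Run to them in turn.
\end{enumerate}
In item 3 we draw $a_{s'}$ as follows. Let $\tau=\frac{1-(1-\gamma)^{s'-s}}{1-(1-\gamma)^r}$, so that $\|\xi_{s'}-\xi^\tau\|\le1$ by (\ref{line}). Fix any $a_\circ\in\cV$. Draw $a$ from $(1-\tau)p^0+\tau p^1$, accept it with probability
\begin{equation}\label{acc}
\frac{(p^0_a)^{1-\tau}(p^1_a)^\tau}{(1-\tau)p^0_a+\tau p^1_a}\cdot\exp\{-\la\xi_{s'}-\xi^\tau,a-a_\circ\ra-1\},
\end{equation}
and repeat until acceptance.

\begin{lemma}\label{l:run}
This procedure generates the process {\rm(\ref{step})} exactly. In expectation it takes $O(M)$ local operations and $O(1+\lambda\sqrt{\phi_0}\ln M+M\phi_0)$ passes.
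\end{lemma}
\begin{proof}
Both factors in (\ref{acc}) are at most $1$, and the accepted vector has law proportional to $e^{-\la\xi_{s'},a\ra}$. The function $G(\tau)=-\ln\sum_a(p^0_a)^{1-\tau}(p^1_a)^\tau$ is concave and vanishes at $0$ and $1$, so $G(\tau)\le2G(1/2)$. A trial therefore succeeds with probability at least $e^{-2}B^2\ge e^{-2}/16$. This settles exactness and the local operations.

Each call makes $O(1)$ passes, and no interval is called twice. Interrupted calls perform disjoint sets of steps, each of load above $1$. So there are at most $\mu:=\mu([0,M))$ of them.

Next, let $r\ge2$, $\mu(I)\le1$ and $\phi_s,\phi_{s+r}\le1/4$. Then $h(p(\xi_s),p(\xi_{s+r}))\le1$, that is, $\sum_a\sqrt{p_a(\xi_s)p_a(\xi_{s+r})}\ge1/2$. Also $\|\xi^1-\xi_{s+r}\|\le1$ by (\ref{line}). By (\ref{f2}), $B\ge e^{-1/2}/2>0.3$, and the call does not fail. A call with $r=1$ never fails.

At most $\mu\log_2M$ dyadic intervals of length $\ge2$ have load above $1$. There are $M-1$ such intervals in all. By Lemma \ref{l:epoch} and Markov's inequality, the expected number of them with $\phi>1/4$ at an endpoint is at most $8M\phi_0$. A failed call generates $2$ calls, and an interrupted one at most $\log_2M$. So the expected number of calls is at most $1+3\bE\mu\log_2M+16M\phi_0$. Finally, $\bE\mu\le\gamma\lambda M\sqrt{8\phi_0}\le6\lambda\sqrt{\phi_0}$.
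\end{proof}

\subsection{Main result, oracle case}
\begin{theorem}\label{th:soft}
In the situation of section \ref{s:sit}, let $\Lambda=\ln N\ln(2/\epsilon)$. The algorithm returns $\hat z\in H$ with $\bE\,\eVI(\hat z)\le\epsilon/4$. In expectation it makes $O(\Lambda/(\lambda\epsilon))$ passes and $O(\Lambda\lambda/\epsilon)$ local operations. For $\lambda=\epsilon^{-1/3}$ these numbers are
\[
O(\Lambda\epsilon^{-2/3})\quad\text{and}\quad O(\Lambda\epsilon^{-4/3}).
\]
If a pass costs $\cT$ and a local operation costs $\cT_0\le\cT$, then the choice $\lambda=\min\{\epsilon^{-1/3},\sqrt{\cT/\cT_0}\}$ gives expected time
\begin{equation}\label{time}
O\big(\Lambda\,[\,\cT\epsilon^{-2/3}+\sqrt{\cT\cT_0}\,\epsilon^{-1}]\big).
\end{equation}
\end{theorem}
\begin{proof}
Let $\xi_t^*$ be the proximal point of $\theta_t$, and put
\[
D_t=V(p(\xi^*_t),p(\theta_t)),\qquad e_t=h(p(\xi^*_t),p(\bar\xi_t)),\qquad\Sigma=\sum_{t<T}\bE D_t .
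\]
The quantity $\Sigma$ is finite, since $D_t\le\lambda\max_H\|F\|$. Lemma \ref{l:epoch} gives $\bE e_t^2\le4^{-J}\bE D_t$, whence
\begin{equation}\label{sume}
\sum_t\bE e_t\le2^{-J}\sqrt{T\Sigma}\le\sqrt{\Omega\Sigma}/(4\lambda^2).
\end{equation}
By (\ref{f1}), $\|\theta_{t+1}-\xi_t^*\|\le\lambda e_t$.

\emph{Movement.} Let $q$ be such that $z_q$ solves the VI, so that $\la F(z),z-z_q\ra\ge0$ on $H$. By (\ref{f4}) with $\xi=\theta_t$, $\xi'=\xi^*_t$, and then by (\ref{f2}),
\[
D_t\le V(q,p(\theta_t))-V(q,p(\xi_t^*))\le V(q,p(\theta_t))-V(q,p(\theta_{t+1}))+\lambda e_t .
\]
Since $V(q,p(0))\le\Omega$, summation and (\ref{sume}) give $\Sigma\le\Omega+\sqrt{\Omega\Sigma}/4$. Hence $\Sigma\le2\Omega$ and $\sum_t\bE e_t\le\Omega/(2\lambda^2)$.

\emph{Accuracy.} Write $z_t=z(\theta_t)$. For every $q$, (\ref{f4}) gives
\[
\lambda\la F(z(\bar\xi_t)),z_{t+1}-z_q\ra\le V(q,p(\theta_t))-V(q,p(\theta_{t+1})).
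\]
By (\ref{f1}) and (\ref{f2}), $\|F(z_{t+1})-F(z(\bar\xi_t))\|\le(\lambda+1)e_t$. Using monotonicity, we obtain
\[
\eVI(\hat z)\le\max_{u\in H}\frac1T\sum_{t=1}^T\la F(z_t),z_t-u\ra\le\frac\Omega{\lambda T}+\frac{2\lambda}T\sum_te_t .
\]
The right hand side has mean at most $2\Omega/(\lambda T)\le\epsilon/4$.

\emph{Cost.} In epoch $j=0,\dots,J-1$ of outer step $t$ we have $\bE\phi_0\le4^{-j}\bE D_t$. Summed over all epochs, $\bE\phi_0$ is thus $O(\Omega)$, and $\bE\sqrt{\phi_0}$ is $O(\sqrt{T\Omega})$. By Lemma \ref{l:run}, the expected number of passes is
\[
O(TJ+\lambda\sqrt{T\Omega}\ln M+\lambda^2\Omega)=O(T\ln(2/\epsilon)),
\]
and that of local operations is $O(TJM)$. For the last choice of $\lambda$ we have $\cT_0\lambda\le\cT/\lambda$, and (\ref{time}) follows.
\end{proof}

\subsection{Applications}
\subsubsection{Games generated by Dynamic Programming}
As in \cite{CJN}, consider a finite system which at time $s$, in state $\sigma$ and under action $\alpha$, emits a nonempty block $\chi_s(\sigma,\alpha)$ and moves to state $\pi_s(\sigma,\alpha)$. A matrix is \emph{generated} by the system if its columns are the concatenated outputs of all trajectories. Split $\xi$ into the corresponding blocks $\xi_s$. The recursion
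\[
U_s(\sigma)=\ln\sum_\alpha\exp\{-\la\xi_s,\chi_s(\sigma,\alpha)\ra+U_{s+1}(\pi_s(\sigma,\alpha))\},
\]
started from zero after the last stage, yields $\Phi(\xi)$ and the transition probabilities of a Markov chain with law $p(\xi)$ \cite{TW}. A forward sweep yields $z(\xi)$. Once alias tables are built, a draw costs $O(K)$. So the soft LMO costs, up to a constant factor, the same as the Bellman recursion implementing the LMO.

\begin{corollary}
Let $S=A^TD$ have entries in $[-1,1]$, where $A,D$ have $K$ rows and are generated by systems whose Bellman recursions cost $\cT$. Let $N$ be the number of entries of $S$. Then mixed strategies with expected duality gap at most $\epsilon$ can be found in expected time
\[
O\big(\ln N\ln(2/\epsilon)\,[\,\cT\epsilon^{-2/3}+\sqrt{\cT K}\,\epsilon^{-1}]\big).
\]
\end{corollary}
Indeed, let $\cV$ consist of the pairs $[u;v]$ formed by a column of $D$ and a column of $A$, and let $F([u;v])=\frac18[v;-u]$. Then (\ref{norm}) holds, $p(\xi)$ is a product distribution, and $\cT_0=O(K)$. The marginals of $\frac1T\sum_tp(\theta_t)$ have duality gap $8\eVI(\hat z)$.

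\subsubsection{Explicit matrix games}\label{s:expl}
Let $S\in[-1,1]^{m\times n}$ be given by its nonzero entries, and let $Z$ be their number plus $m+n$. We want to solve $\min_{x\in\Delta_m}\max_{y\in\Delta_n}x^TSy$, where $\Delta_m,\Delta_n$ are the probability simplices.

\begin{corollary}\label{c:sparse}
A pair of strategies with duality gap at most $\epsilon$ can be found in expected time
\[
\tO\big(Z\epsilon^{-2/3}+Z^{3/4}\epsilon^{-1}\big)
\]
and memory $\tO(Z)$. It can also be found in expected time $\tO(Z\epsilon^{-6/7})$.
\end{corollary}
\begin{proof}
Take $\cV=\{[e_i;e_j]\}$ and $F([x;y])=\frac18[Sy;-S^Tx]$. A pass costs $O(Z)$. At most $2\sqrt Z$ rows of $Q$ have more than $\sqrt Z$ nonzeros. For these rows we keep the entries of $Qy_s$ up to date, at cost $O(\sqrt Z)$ per step. Any other entry is computed from its row when needed. Thus $\cT_0=O(\sqrt Z)$, and (\ref{time}) applies. We compute the gap of the output in time $O(Z)$, and repeat if it is too large.

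For $Z\ge\epsilon^{-4/7}$ the resulting bound is $\tO(Z\epsilon^{-6/7})$. For smaller $Z$ we use the interior point method of \cite{CLS}, which solves the game to accuracy $\epsilon$ in expected time $\tO((m+n)^{5/2})$.
\end{proof}

\subsection{Optimality}
Call a soft LMO \emph{$\delta$-accurate} if its draws are exact, it returns $\Phi(\xi)$ within $\delta$, and in place of $z(\xi)$ it returns the mean of some distribution within total variation distance $\delta$ of $p(\xi)$. Theorem \ref{th:soft} survives such errors. If $\max_H\|F\|\le1$ and $\delta\le c\epsilon^5$, it holds with $0.3\epsilon$ in place of $\epsilon/4$; see section \ref{a:rob}.

\begin{theorem}\label{th:low}
Let $\epsilon$ be small enough, $\delta\in(0,1)$ and $R\ge1$. There are $K$ and $N$, bounded by a polynomial in $R/(\epsilon\delta)$, and an operator $F$ of a bilinear SP problem, with the following property. Suppose that a randomized method accesses $\cV$ only through a $\delta$-accurate soft LMO and makes at most $R$ draws. Suppose that it achieves $\eVI\le\epsilon$ with probability at least $2/3$ whenever {\rm(\ref{norm})} holds and $\max_H\|F\|\le1$. Then in the worst case it calls the oracle at least
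\[
c\,\epsilon^{-2/3}/\ln^{1/3}(1/\epsilon)
\]
times.
\end{theorem}
When $R$ and $1/\delta$ are polynomial in $1/\epsilon$, Theorems \ref{th:soft} and \ref{th:low} match up to logarithmic factors.

\section{Decomposition of Sparse Matrix Games}\label{s:sparse}
\subsection{Situation and main result}
We return to the explicit game of section \ref{s:expl}.

\begin{theorem}\label{th:sqrt}
For every $S\in[-1,1]^{m\times n}$ and $\epsilon\in(0,1)$, a pair of strategies with duality gap at most $\epsilon$ can be found in expected time
\[
\tO\big(Z/\sqrt\epsilon+\epsilon^{-30}\big).
\]
\end{theorem}
We have not tried to reduce the additive term. The point is that it depends on the size of the game only through logarithms.

The notation is now reset. Let
\[
H=\Delta_m\times\Delta_n,\qquad Q=\begin{bmatrix}0&S\\-S^T&0\end{bmatrix},\qquad{\rm Gap}(z)=\max_{z'\in H}\la Qz,z-z'\ra,\qquad\bar\eta=4(1+\ln Z)/\epsilon .
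\]
The coordinates form two \emph{blocks}, one for each player. Let $d_i$ be one plus the number of nonzeros in row $i$ of $Q$. Let $\pi\in H$ be proportional to $(d_i)$ within each block, so that $\pi_i\ge d_i/Z$. ``With high probability'' (w.h.p.) means with failure probability at most $(Z\bar\eta)^{-C}$, where $C$ can be made as large as we wish. This allows union bounds over all the events below.

\subsection{A short regularization path}
With exponential weights, a coordinate of tiny weight can fluctuate without affecting any divergence. We therefore use weights with a polynomial tail. Let
\[
g(u)=\begin{cases}e^u,&u\ge0,\\1/(1-u),&u\le0,\end{cases}\qquad\varsigma(u)=\max\{1,1-u\}.
\]
Then $(\ln g)'=1/\varsigma$ and $\varsigma^{-2}\le g'\le g$. For $\xi\in\bR^{m+n}$ put $z_i(\xi)=\pi_ig(\sigma_i(\xi)-\xi_i)$, where $\sigma(\xi)$ is constant on each block and is chosen so that $z(\xi)\in H$. Since $g$ is increasing, $\sigma(\cdot)$ is $1$-Lipschitz in $\|\cdot\|_\infty$. For $0\le\eta\le\bar\eta$ define
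\[
z^\eta=z(\eta Qz^\eta),\qquad x^\eta=\eta z^\eta,\qquad\sigma^\eta=\sigma(Qx^\eta),\qquad u^\eta=\sigma^\eta-Qx^\eta .
\]
Dots denote derivatives in $\eta$.

\begin{lemma}\label{l:path}
The path is well defined and continuously differentiable, and ${\rm Gap}(z^{\bar\eta})\le\epsilon/2$. We have $\|\dot z\|_1\le2$, $\|\dot u\|_\infty\le6\bar\eta$ and $u_i\ge-2\bar\eta$. There is a function $v(\eta)\ge0$ such that
\[
\sum_i\pi_i\Big(\frac{\dot u_i}{\varsigma(u_i)}\Big)^2\le v^2,\qquad\int_0^{\bar\eta}v\,d\eta=\tO(1),\qquad\int_0^{\bar\eta}\|\dot x\|_1\,d\eta=\tO(1/\epsilon).
\]
\end{lemma}

\subsection{Decomposition of the matrix}
A \emph{class} $\mathcal C$ consists of the coordinates $i$ of one block with $d\le d_i<2d$, where $d$ is a given power of $2$. Note that $d|\mathcal C|\le Z$. Column $j$ of $Q$ is \emph{heavy for $\mathcal C$} if it has at least $\epsilon|\mathcal C|$ nonzeros in the rows from $\mathcal C$. Write $Q=Q'+Q''$, where $Q'$ keeps the entries $(i,j)$ such that $j$ is heavy for the class of $i$. In the rows from $\mathcal C$,
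\begin{equation}\label{dec}
\begin{array}{l}
Q'\text{ has at most }2d/\epsilon\text{ nonzero columns},\\
\text{each column of }Q''\text{ has fewer than }\epsilon|\mathcal C|\text{ nonzeros}.
\end{array}
\end{equation}
Put $|y|=\|Q'y\|_\infty+\|Q''y\|_\infty$, so that $|y|\le2\|y\|_1$.

\subsection{Following the path by sampling}
Let $T$ be a power of $2$ in $[C\bar\eta^3,2C\bar\eta^3]$, with $C$ large. Let $\theta=1/T$ and $\eta_t=t\bar\eta/T$. We write $z_t,x_t,\sigma_t,u_t$ for the values at $\eta_t$. Step $t=1,\dots,T$ produces a sparse $y_t\in H$ and a block-constant $\tilde\sigma_t$ such that
\begin{equation}\label{track}
\bar\eta\,|y_t-z_t|+\|\tilde\sigma_t-\sigma_t\|_\infty\le\theta .
\end{equation}
We start with $\tilde\sigma_0=0$ and any vertex $y_0$ of $H$.

\begin{lemma}\label{l:track}
Let $t=1$, or let {\rm(\ref{track})} hold for $t-1$. Suppose we hold weights $q_i\in[z_{t,i}/e,\,e\,z_{t,i}]$ which, like their sum, can be read in time $\tO(1)$, and from which we can sample in time $\tO(1)$. Then w.h.p.\ we can achieve {\rm(\ref{track})} for $t$ with $\tO(\bar\eta^{12})$ draws. Up to logarithmic factors, the work per draw is the evaluation of one entry of $Qy$, where $y$ is supported on the support of $y_{t-1}$ and the drawn indices. The vector $y_t$ is supported on the same set.
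\end{lemma}
So every $y_t$ has $\tO(\bar\eta^{15})$ nonzeros. With the rows of $Q$ sorted, an entry of $Qy$ costs $\tO(\bar\eta^{15})$, and all the steps together cost $\tO(\bar\eta^{30})$. Moreover,
\[
{\rm Gap}(y_T)\le{\rm Gap}(z_T)+2\|Q(y_T-z_T)\|_\infty\le\epsilon .
\]
What remains is the main task: to maintain the weights $q$.

\subsection{Maintaining the weights}
Put $\tilde u_t=\tilde\sigma_t-\eta_tQy_t$ and $\tilde u'_t=\tilde\sigma_t-\eta_tQ'y_t$. By (\ref{track}),
\begin{equation}\label{appr}
\|\tilde u_t-u_t\|_\infty\le\theta,\qquad\|\tilde u'_t-(u_t+Q''x_t)\|_\infty\le\theta .
\end{equation}
For each $i$ we store a number $\hat u_i$, initially $0$, and keep $q_i=\pi_ig(\hat u_i)$ in a tree of partial sums. To \emph{refresh} $i$ at step $t$ means to set $\hat u_i=\tilde u_{t,i}$. This costs $\tO(d_i)$. All coordinates count as refreshed at step $0$.

A \emph{window} is a set of steps $(t-2^k,t]$ with $2^k$ dividing $t$. There are fewer than $2T$ windows, and each step lies in $\log_2(2T)$ of them. Put
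\[
\nu=\frac{\sqrt\epsilon}{20},\qquad\tau=\frac1{20\log_2(2T)},\qquad\alpha_{tj}=|x_{t,j}-x_{t-1,j}|,\qquad\ell_i(I)=\sum_{t\in I}\ \sum_{j:\,Q''_{ij}\ne0}\alpha_{tj}.
\]
After computing $y_t$ and $\tilde\sigma_t$ we apply two rules.

\paragraph{Rule 1.} Each column $j$ \emph{fires} a Poisson number of times with mean $R\tilde\alpha_{tj}$. Here $R=C\ln(Z\bar\eta)/\nu$, and
\[
\tilde\alpha_{tj}=|\check x_{t,j}-\check x_{t-1,j}|+2\theta(\check x_{t,j}+\check x_{t-1,j}),\qquad\check x_{t,j}=\eta_t\pi_jg(\tilde u_{t,j}).
\]
When $j$ fires, refresh every $i$ with $Q''_{ij}\ne0$.

\paragraph{Rule 2.} For each window $I=(t',t]$ ending at $t$, define $\Delta^I_i=0$ if $i$ has been refreshed during $I$, and
\[
\Delta^I_i=(\tilde u'_{t,i}-\tilde u'_{t',i})/\varsigma(\hat u_i)
\]
otherwise. Refresh every $i$ with $|\Delta_i^I|\ge\tau$.

\begin{lemma}\label{l:inv}
W.h.p.\ the following holds at the end of every step $t$.
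\begin{enumerate}
\item[\rm(i)] If $i$ was not refreshed during an interval $I$ of steps ending at $t$, then $\ell_i(I)\le\nu$.
\item[\rm(ii)] For all $i$ and all $\eta\in[\eta_t,\eta_{t+1}]\cap[0,\bar\eta]$, we have $|u^\eta_i-\hat u_i|\le\varsigma(\hat u_i)/2$. Consequently $\varsigma(u^\eta_i)\le2\varsigma(\hat u_i)$ and $q_i\in[z^\eta_i/e,\,e\,z^\eta_i]$.
\end{enumerate}
\end{lemma}
\begin{proof}
We use induction on $t$. Item (ii) for $t-1$ supplies the weights needed in Lemma \ref{l:track}, so (\ref{appr}) holds for $t$. Then $\check x_{t,j}$ is within a factor $e^{\theta}$ of $x_{t,j}$, whence
\begin{equation}\label{alpha}
\alpha_{tj}\le\tilde\alpha_{tj}\le\alpha_{tj}+O(\theta)(x_{t,j}+x_{t-1,j}).
\end{equation}
The numbers $\ell_i(I)$ are deterministic. If $\ell_i(I)>\nu$, the probability that (\ref{alpha}) holds throughout $I$ and yet Rule 1 does not refresh $i$ during $I$ is at most $e^{-R\nu}$. This gives (i).

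Let $i$ be last refreshed at step $t_0\le t$. The interval $(t_0,t]$ is a disjoint union of at most $2\log_2(2T)$ windows, and Rule 2 selected $i$ in none of them. Hence $|\tilde u'_{t,i}-\tilde u'_{t_0,i}|\le\varsigma(\hat u_i)/10$. By (i), $|(Q''(x_t-x_{t_0}))_i|\le\nu$. With (\ref{appr}) and $\|\dot u\|_\infty\le6\bar\eta$, this yields
\[
|u_i^\eta-\hat u_i|\le\varsigma(\hat u_i)/10+\nu+3\theta+6\bar\eta^2/T\le\varsigma(\hat u_i)/2 .
\]
The consequences follow because $\varsigma$ is $1$-Lipschitz and $(\ln g)'=1/\varsigma$.
\end{proof}

\subsection{Proof of Theorem \ref{th:sqrt}}
Sorting and decomposing $Q$ takes time $\tO(Z)$. We bound the cost of the two rules up to the first failure of a high probability event.

\paragraph{Cost of Rule 1.} By (\ref{alpha}) and Lemma \ref{l:inv}, $\tilde\alpha_{tj}\le C\bar\eta q_j$, with $q$ as it stood before step $t$. So the firings can be generated by thinning. We draw a Poisson sample with intensities $RC\bar\eta q_j$, and keep each drawn $j$ with probability $\tilde\alpha_{tj}/(C\bar\eta q_j)$. Over all steps this costs $\tO(TR\bar\eta\cdot\bar\eta^{15})$, which is $\tO(\bar\eta^{30})$.

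By (\ref{alpha}) and Lemma \ref{l:path}, the expected number of firings is at most
\[
R\Big[\int_0^{\bar\eta}\|\dot x\|_1\,d\eta+O(T\theta\bar\eta)\Big]=\tO(\epsilon^{-3/2}).
\]
By (\ref{dec}), one firing costs $\tO(\sum_{\mathcal C}\epsilon|\mathcal C|d)=\tO(\epsilon Z)$. The total is $\tO(Z/\sqrt\epsilon)$.

\paragraph{Implementation of Rule 2.} Let $G$ have $k=O(\ln(Z\bar\eta))$ rows, $m+n$ columns $G_i$, and independent $\mathcal N(0,1/k)$ entries. Build a balanced binary tree on each class $\mathcal C$. At a node with set of leaves $\mathcal A$, store
\[
\sum_{i\in\mathcal A}\frac{G_i}{\varsigma(\hat u_i)}\qquad\text{and}\qquad\sum_{i\in\mathcal A}\frac{G_i\,Q'_{i,:}}{\varsigma(\hat u_i)},
\]
the latter only on the columns which occur in these rows. This takes space $\tO(Z)$. Rescaling or removing row $i$ takes time $\tO(d_i)$.

To process a window $I$, we temporarily remove the rows refreshed during $I$. This multiplies the cost of refreshes by $O(\ln T)$. A node then gives the vector $\sum_{i\in\mathcal A}G_i\Delta_i^I$ in time $\tO(\min\{d/\epsilon,\sum_{i\in\mathcal A}d_i\})$, by (\ref{dec}). At the root we use the sparsity of $y_t$ and $y_{t'}$ instead, and spend $\tO(\bar\eta^{15})$. Starting from the root, we visit the children of every node at which this vector has Euclidean norm at least $\tau/2$. At the leaves reached, we compute $\Delta_i^I$ exactly.

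In the run in which Rule 2 is applied exactly, the vectors $\Delta^I$ are independent of $G$. So w.h.p.\ the norm computed at every node is within a factor $2$ of $\|\Delta^I_{\mathcal A}\|_2$, and the implemented run coincides with the exact one. At each depth, at most $16\|\Delta^I_{\mathcal C}\|_2^2/\tau^2$ nodes are expanded, and these nodes are disjoint. Apart from the root, the cost of the pair $(I,\mathcal C)$, including the resulting refreshes, is therefore
\begin{equation}\label{cost}
\tO\Big(\min\Big\{Z,\ \frac d\epsilon\,\|\Delta^I_{\mathcal C}\|_2^2\Big\}\Big).
\end{equation}
The roots cost $\tO(T\bar\eta^{15})$ in total.

\paragraph{Cost of Rule 2.} For $I=(t',t]$, write $\int_I$ for the integral over $[\eta_{t'},\eta_t]$. If $i$ has not been refreshed during $I$, then (\ref{appr}) and Lemma \ref{l:inv} give
\[
|\Delta^I_i|\le2\int_I\frac{|\dot u_i|}{\varsigma(u_i)}+\ell_i(I)+2\theta,\qquad\ell_i(I)\le\nu .
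\]
We have $\pi_i\ge d/Z$ on $\mathcal C$. By (\ref{dec}), $\sum_{i\in\mathcal C}\ell_i(I)\le\epsilon|\mathcal C|\int_I\|\dot x\|_1$. So Minkowski's inequality and Lemma \ref{l:path} yield
\[
\|\Delta^I_{\mathcal C}\|^2_2\le C\Big[\frac Zd\Big(\int_Iv\Big)^2+\nu\epsilon|\mathcal C|\int_I\|\dot x\|_1+|\mathcal C|\theta^2\Big].
\]
Using $\min\{1,a^2\}\le a$ for $a\ge0$, and $d|\mathcal C|\le Z$, we see that (\ref{cost}) is at most
\[
\tO\Big(\frac Z{\sqrt\epsilon}\int_Iv+Z\sqrt\epsilon\int_I\|\dot x\|_1+\frac{Z\theta^2}\epsilon\Big).
\]
Windows of equal length are disjoint, and the numbers of lengths and of classes are logarithmic. By Lemma \ref{l:path}, the sum over all $(I,\mathcal C)$ is $\tO(Z/\sqrt\epsilon)$.

\medskip
By Markov's inequality, with probability at least $1/2$ the method returns $y_T$ with ${\rm Gap}(y_T)\le\epsilon$ within time $\tO(Z/\sqrt\epsilon+\bar\eta^{30})$. We stop it at that time, check the gap in time $O(Z)$, and restart if necessary. \qed

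\section{Relation to earlier work}\label{s:rel}
\paragraph{Running times.} Besides $\tO(Z/\epsilon)$, the known first order bounds for matrix games are
\begin{itemize}
\item $\tO((m+n)/\epsilon^2)$ \cite{GK};
\item $\tO(Z+\sqrt{Z(m+n)}/\epsilon)$ \cite{CJST19};
\item $\tO(Z+\rho\sqrt Z/\epsilon)$, where $\rho$ is the largest Euclidean norm of a row or column \cite{CJST20};
\item $\tO(mn+m(n/\epsilon)^{2/3}+n/\epsilon^2)$ \cite{CJJS24}.
\end{itemize}
For dense or uniformly sparse matrices these can be better than our bounds. For $m=n$, $Z=O(n)$ and a full row of $\pm1$'s, none of them is below $n/\epsilon$. Theorem \ref{th:sqrt} does not contradict the lower bounds of \cite{KS,WF}, because our method reads individual entries.

For games generated by Dynamic Programming, soft Bellman recursions were used in \cite{FLLK,BHKLL}, with a number of passes of order $1/\epsilon$ or more. When the rank $K$ is small, the cutting plane approach of \cite{CJN} remains preferable. A soft LMO is a stronger oracle than an LMO, and we claim nothing for domains, such as nuclear norm balls, where only the latter is cheap.

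\paragraph{Tools.} A proximal outer loop with a variance-reduced inner loop which samples from a difference is due to \cite{CJST19}. The exponent $2/3$ appears in ball acceleration \cite{CJJS21,CJJS24}. The work closest to section \ref{s:soft} is \cite{KOS}, which also exploits the bounded movement of proximal iterates. Rejection sampling from an outdated Gibbs distribution is used in \cite{ACJJS,BGJST}. The accuracy bound in Theorem \ref{th:soft} is an accuracy certificate in the sense of \cite{NOR}. Our lower bound combines a chain of constraints, as in \cite{KS}, with the idea of hiding the important constraints among many others \cite{CJJS21}.

In section \ref{s:sparse}, locating large changes by sketches over dyadic windows comes from interior point methods \cite{BLSS}. Mixing entropy with a logarithmic barrier comes from bandit problems \cite{BCL}. What we add is the lazy sampling along segments, with the amortization of Lemma \ref{l:run}, and the decomposition (\ref{dec}), which makes the cost of sketching independent of the number of strategies of the opponent.

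\appendix
\section{Appendix}
\subsection{Proof of Theorem \ref{th:low}}
\emph{The instance.} Let $k$ be a large integer, and let $n$ be a power of $2$ of order $k^5$. Put
\[
\kappa=1-\frac1k,\qquad\beta=\frac1{3\sqrt k},\qquad\sigma=\frac1{2\sqrt{\ln(40k^2)}},\qquad L=\Big\lceil\frac{20Rk}\delta\Big\rceil .
\]
Let $h_1,\dots,h_n\in\{\pm1\}^n$ be the rows of a Hadamard matrix, and let $v_1,\dots,v_k$ be independent and uniform in $\{\pm1\}^n$. Let $\mathcal W\subset\bR^{n+1}$ consist of $L$ copies of each vector $[\pm h_i;0]$, together with the \emph{chain}
\[
g_0=\sigma[-v_1;\beta],\qquad g_l=\sigma[\kappa v_l-v_{l+1};0],\quad1\le l<k .
\]
Take $\cV=\{\pm e_i\}_{i\le n}\times\mathcal W$ and $F([x;w;w_0])=\frac18[w;-x;-1]$. Then (\ref{norm}) holds and $\|F\|\le1$ on $H$. The VI describes the minimization of $\psi(x)=\max_{g\in\mathcal W}\la g,[x;1]\ra$ over the unit $\ell_1$-ball, and $8\eVI\ge\psi(x)-\min\psi$.

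\emph{The optimal value.} Let $\tau=\sigma/(100k^2)$. By Hoeffding's inequality, with probability at least $0.95$ all the products $\la v_l,v_{l'}\ra$ with $l\ne l'$, and all the products $\la h_i,v_l\ra$, are at most $n\tau$ in magnitude. In this case consider $x^*=\frac{2\beta}n\sum_lv_l$. We have $\|x^*\|_1\le\sqrt n\|x^*\|_2\le1$ and $|\la v_l,x^*\ra-2\beta|\le2\beta k\tau$. So all chain terms are nonpositive at $x^*$, and $\psi(x^*)\le2\beta k\tau=\sigma\beta/(50k)$.

Now let $x$ satisfy $\la v_k,x\ra\le0$, and put $\eta=\psi(x)/\sigma\ge0$. The chain gives $\la v_1,x\ra\ge\beta-\eta$ and $\la v_{l+1},x\ra\ge\kappa\la v_l,x\ra-\eta$. Hence $0\ge\kappa^{k-1}\beta-k\eta$, that is, $\psi(x)\ge\sigma\beta/(ek)$. So every point with such an $x$-component has $\eVI\ge\sigma/(72k^{3/2})$.

\emph{Hiding the chain.} Suppose the method makes at most $k-1$ calls. Consider the ideal process in which the $j$-th call, and the draws from its sampler, are answered as if $g_j,\dots,g_{k-1}$ were absent. In this process the $j$-th query is independent of $v_j,\dots,v_k$, and the output is independent of $v_k$. So $\la v_k,x\ra\le0$ with probability at least $1/2$.

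Let $u$ be the part of the $j$-th query which multiplies $w$. By Hoeffding's inequality, for $l\ge j$,
\[
{\rm Prob}\{|\la[u;0],g_l\ra|>\|u\|_2\}\le2e^{-1/(4\sigma^2)}=1/(20k^2).
\]
With probability at least $0.95$ none of these events occurs. On the other hand, $\max_i|\la h_i,u\ra|\ge\|u\|_2$. So at every call, the total Gibbs weight of the absent vectors is at most $k/L\le\delta$ times that of the others. The ideal values of $\Phi$ and $z$ are then admissible answers of a $\delta$-accurate oracle. The true draws can be coupled with the ideal ones so that all of them agree except with probability $Rk/L\le0.05$.

Thus the method has $\eVI\ge\sigma/(72k^{3/2})$ with probability at least $0.5-0.15>1/3$. It remains to take the largest $k$ for which $\sigma/(72k^{3/2})>\epsilon$. \qed

\subsection{Theorem \ref{th:soft} with a $\delta$-accurate oracle}\label{a:rob}
We run the same algorithm with the returned values. The number $B$ and the first factor in (\ref{acc}) change by factors in $[e^{-2\delta},e^{2\delta}]$, and that factor remains at most $1$. The proof of Lemma \ref{l:run} has slack $0.3>1/4$, so its classification of calls is unchanged. The conditional law of $a_s$ is within total variation distance $O(\delta)$ of $p(\xi_s)$.

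Since $|w_s|\le1$, the conditional means of $g_s$, $w_s^2$ and $\|g_s\|^2$ change by $O(\delta)$. So the mean of the right hand side of (\ref{rec}) grows by $O(\gamma\lambda\delta)$, and the three bounds of Lemma \ref{l:epoch} grow by $O(\lambda\delta)$.

In the proof of Theorem \ref{th:soft}, replace $e_t$ with $e_t+\delta$. The bound (\ref{sume}) grows by $O(T\sqrt{\lambda\delta})$. For $\delta\le c\epsilon^5$, this adds at most $\Omega/4$ to the inequality for $\Sigma$, so that still $\Sigma\le2\Omega$. It adds $O(\lambda\sqrt{\lambda\delta})\le\epsilon/40$ to the expected inaccuracy. The expected number of passes grows by $O(1)$ per epoch. Finally, using the returned means in $\hat z$ changes $\eVI$ by at most $\delta\max_H\|F\|\le\epsilon/40$. \qed

\subsection{Proof of Lemma \ref{l:path}}
Let $\omega(z)=\sum_i\pi_i\varphi(z_i/\pi_i)$, where $\varphi(t)=t\ln t-t+1$ for $t\ge1$ and $\varphi(t)=t-1-\ln t$ for $0<t\le1$. Then $\varphi\ge0$ and $\varphi'=g^{-1}$, so $z(\xi)$ minimizes $\la\xi,z\ra+\omega(z)$ over $H$. As $g'\le g$, we have $\nabla^2\omega(z)\succeq{\rm Diag}(1/z_i)$. Hence $\omega$ is strongly convex on $H$, with modulus $1/2$ with respect to $\|\cdot\|_1$.

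The point $z^\eta$ exists by Brouwer's theorem. It is unique, because $\nabla\omega+\eta Q$ is strictly monotone. The map $z(\cdot)$ is continuously differentiable, with Jacobian $-W\preceq0$. The matrix $I+\eta WQ$ is nonsingular. Indeed, $y=-\eta WQy$ implies $\eta\la Qy,WQy\ra=-\la Qy,y\ra=0$, whence $y=0$. So the path is continuously differentiable.

From now on we omit the superscript $\eta$. Since $z$ and $\pi$ both belong to $H$, each block contains a coordinate with $u_i\ge0$. As $\|Qz\|_\infty\le1$, we get $u_i\ge-2\eta$. Also $u_i\le\ln(1/\pi_i)\le\ln Z$. Therefore
\[
0\le\omega(z)\le\bar\omega:=2\ln Z+2\ln(1+2\bar\eta).
\]
We always have $-z_iu_i\le\pi_i$. So for $z'\in H$,
\[
\eta\la Qz,z-z'\ra=\la u,z'-z\ra\le2\ln Z+2,
\]
which gives ${\rm Gap}(z^{\bar\eta})\le\epsilon/2$.

Define $v^2=\la\dot z,\dot u\ra=\sum_i\pi_ig'(u_i)\dot u_i^2$. The inequality $g'\ge\varsigma^{-2}$ gives the required lower bound on $v^2$. The inequality $g'\le g$ gives $\|\dot z\|_1\le\sqrt2\,v$. Now $\dot u=\dot\sigma-Qz-\eta Q\dot z$, the matrix $Q$ is skew-symmetric, and $\dot z$ sums to zero on each block. Hence
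\[
v^2=-\la\dot z,Qz\ra,\qquad\frac d{d\eta}\omega(z)=\la u,\dot z\ra=\eta v^2 .
\]
The first identity yields $v^2\le\|\dot z\|_1\le\sqrt2\,v$. So $v\le\sqrt2$ and $\|\dot z\|_1\le2$, and then $\|\dot u\|_\infty\le2\|Q\dot x\|_\infty\le2+4\eta\le6\bar\eta$. The second identity and the Cauchy inequality yield
\[
\int_0^{\bar\eta}v\le\sqrt2+\Big(\int_1^{\bar\eta}\frac{d\eta}\eta\Big)^{1/2}\Big(\int_1^{\bar\eta}\eta v^2\,d\eta\Big)^{1/2}\le\sqrt2+\sqrt{\bar\omega\ln\bar\eta}.
\]
Finally, $\|\dot x\|_1\le2+\sqrt2\,\bar\eta v$. \qed

\subsection{Proof of Lemma \ref{l:track}}
Write $\eta=\eta_t$, $z^*=z_t$ and $\xi^*=\eta Qz^*$. Let $\vartheta=c\theta/\bar\eta^2$, with $c$ small.

\emph{Estimating $z(\xi)$.} Let $\|\xi-\xi^*\|_\infty\le1$. Then $\sigma(\xi)-\xi$ is within $2$ of $u_t$, so $z_i(\xi)\le e^3q_i$. Draw $B=\tO(\vartheta^{-2})$ independent indices $i_k$ with probabilities proportional to $q$. For block-constant $\sigma$ put
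\[
\hat z[\sigma]=\frac{\|q\|_1}B\sum_{k=1}^B\frac{\pi_{i_k}g(\sigma_{i_k}-\xi_{i_k})}{q_{i_k}}\,e_{i_k}.
\]
At $\sigma=\sigma(\xi)$, this is an average of independent vectors with mean $z(\xi)$ and $\ell_1$-norm $O(1)$. By Hoeffding's inequality, w.h.p.\ $|\hat z[\sigma(\xi)]-z(\xi)|\le\vartheta$, and both block sums are within $\vartheta$ of $1$.

By bisection, find $\hat\sigma$ at which both block sums are within $\vartheta$ of $1$. Rescale the blocks of $\hat z[\hat\sigma]$ to get $\hat z\in H$. The entries of $\hat z[\sigma]$ increase with $\sigma$, so $\|\hat z[\hat\sigma]-\hat z[\sigma(\xi)]\|_1\le4\vartheta$. Within distance $1$ of $\sigma(\xi)$, their logarithmic derivatives are at least $1/(2\bar\eta+4)$. Hence
\begin{equation}\label{estz}
|\hat z-z(\xi)|=O(\vartheta),\qquad\|\hat\sigma-\sigma(\xi)\|_\infty=O(\bar\eta\vartheta).
\end{equation}

\emph{The iteration.} Let $\gamma=1/(64\bar\eta^2)$ and $y^0=y_{t-1}$. Put
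\[
\xi^s=\eta Qy^s,\qquad y^{s+1}=(1-\gamma)y^s+\gamma\hat z^s,
\]
where $\hat z^s$ is the estimate of $z(\xi^s)$. By (\ref{track}) and $\|\dot z\|_1\le2$, we have $\|\xi^0-\xi^*\|_\infty\le\theta+2\bar\eta^2/T\le1/(4\bar\eta)$. For $t=1$ the same bound holds because $\eta_1=\bar\eta/T$.

Let $\Phi(\xi)=\max_{z\in H}[-\la\xi,z\ra-\omega(z)]$ and $\phi(\xi)=\Phi(\xi)-\Phi(\xi^*)+\la\xi-\xi^*,z^*\ra$. The function $\phi$ is convex, and the strong convexity of $\omega$ gives
\[
\phi(\xi+\zeta)\le\phi(\xi)+\la\zeta,z^*-z(\xi)\ra+\|\zeta\|_\infty^2,\qquad\|z(\xi)-z^*\|_1^2\le4\phi(\xi).
\]
Put $\phi_s=\phi(\xi^s)$ and $\rho_s=\|z(\xi^s)-z^*\|_1$. Suppose that $\|\xi^s-\xi^*\|_\infty\le1$, so that (\ref{estz}) applies. We have
\[
\xi^{s+1}=(1-\gamma)\xi^s+\gamma\xi^*+\gamma\eta Q(\hat z^s-z^*).
\]
Arguing as for (\ref{rec}), and using the skew symmetry of $Q$, we get
\[
\phi_{s+1}\le(1-\gamma)\phi_s+O(\gamma\eta\vartheta\rho_s)+\frac{\gamma^2\eta^2}{1-\gamma}(\rho_s+O(\vartheta))^2\le(1-\gamma/2)\phi_s+O(\gamma\bar\eta^2\vartheta^2).
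\]
Since $\phi_0\le(4\bar\eta)^{-2}$, it follows that
\[
\rho_s\le(1-\gamma/2)^{s/2}/(2\bar\eta)+O(\bar\eta\vartheta).
\]
In particular, $\eta\|Q(\hat z^s-z^*)\|_\infty\le\eta(\rho_s+O(\vartheta))\le1$. So $\|\xi^{s+1}-\xi^*\|_\infty\le1$, and the supposition propagates. Moreover,
\[
|y^{s+1}-z^*|\le(1-\gamma)|y^s-z^*|+\gamma(2\rho_s+O(\vartheta)).
\]
After $\tO(1/\gamma)$ iterations we have $|y^s-z^*|=O(\bar\eta\vartheta)$. Then $\|\xi^s-\xi^*\|_\infty=O(\bar\eta^2\vartheta)$, and by (\ref{estz}) the corresponding $\hat\sigma$ is within $O(\bar\eta^2\vartheta)$ of $\sigma_t$. Taking $y_t=y^s$ and $\tilde\sigma_t=\hat\sigma$, we obtain (\ref{track}). The number of draws is $\tO(B/\gamma)=\tO(\bar\eta^{12})$. \qed

\end{document}
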